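\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\LL}{\mathcal L}
\newcommand{\BB}{\mathbb B}
\newcommand{\VV}{\mathcal V}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nn}[1]{[\![#1]\!]}

\title{Finite crystallisation and boundary layers in a planar particle system with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ identical particles in the plane which interact through a pair potential with a steep, smooth well and a tail of infinite range. Examples are the Morse potential and the $(2p,p)$ Lennard-Jones potential with large exponent. We prove that, for every $N$, every ground state is a slightly deformed, simply connected piece of the triangular lattice, without a single vacancy, dislocation or grain boundary. The deformation is a boundary layer, whose strain decays in mean square like the inverse distance to the surface. The difficulty is that this layer can store an energy of order $\sqrt N$, whereas a defect may cost only one bond. We overcome it by rebuilding any ground state into a perfect crystal with almost the same surface, and by transporting the equilibrium stress of that crystal back to the ground state.
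\end{abstract}

\maketitle

\noindent\textbf{Keywords}: particle system, crystallisation, boundary layer, surface relaxation, Lennard-Jones potential.\\
\textbf{MSC}: 82D25, 74G65, 70C20, 52C15.

\section{Introduction}

Noble gas clusters, adsorbed monolayers and colloidal aggregates are commonly described as systems of identical particles which interact in pairs. At low temperature the relevant configurations are the \emph{ground states}, and the crystallisation conjecture asserts that these are pieces of a periodic lattice \cite{BL15}. For a realistic potential this can only be true up to a deformation. Particles near the surface lack some of their distant neighbours, and they leave their lattice sites to restore the balance of forces. Crystallisation of a finite cluster is therefore tied to a boundary layer problem.

In one dimension both questions are well understood. Crystallisation for the Lennard-Jones potential goes back to \cite{GR79}. Boundary layers with interactions of infinite range were analysed by Hall, Hudson and van Meurs \cite{HHM16} for repulsive particles, and in \cite{JKST21} for Lennard-Jones chains. Lennard-Jones interactions and surface effects in higher dimensions are both named in \cite{HHM16} as directions for further work. In higher dimensions the particles have no natural ordering, and the lattice relative to which a boundary layer is measured has to be found first.

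In the plane, two kinds of result are available. The first identifies the ground states for every $N$, but requires short-range potentials which are singular at their minimum, such as the sticky disc \cite{Har74,HR80,DF18} or the affine soft disc \cite{Rad81,DD23}; see \cite{FK23} for models with angular terms. These ground states lie exactly on a lattice and have no boundary layer. The second kind allows smooth long-range potentials, but concerns the energy per particle, or systems without a free surface. It includes the theorem of Theil \cite{The06} and recent work on universal optimality and Wigner crystals \cite{OAI26,MS26}. De Luca and Friesecke \cite{DF18} ask what can be said about the particle positions in a finite ground state when the potential is smooth and close to the sticky disc. For the $(2p,p)$ potentials the question is posed again in \cite[Problem A]{Luo26}, where the case $N=4$ is solved. Here we prove crystallisation for all $N$ when the well is sufficiently steep.

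\subsection{Setting}\label{sec:setting}
We identify the plane with $\mathbb C$. A \emph{ground state} is a minimiser of
\[
E(X)=\sum_{\{x,y\}\subset X}V(|x-y|)
\]
among all sets $X\subset\mathbb C$ of $N$ points. Our assumptions on $V:(0,\infty)\to(-\infty,\infty]$ involve one small parameter $\delta\in(0,1)$.

\medskip
\begin{center}\fbox{\begin{minipage}{0.9\textwidth}
\begin{description}[leftmargin=*]
\item[(Sing)] $V(r)\ge1/\delta$ for $r\le1-\delta$;
\item[(Reg)] $V(1)=-1$, and there is $\kappa\ge1/\delta$ such that $V$ is $C^3$ on $[1-\frac1\kappa,1+\frac1\kappa]$, with $V''(1)=\kappa$ and $|V'''|\le\kappa^2$ there;
\item[(Well)] $V(1+t)+1\ge\frac1{100}\min\{\kappa t^2,|t|\}$ for $|t|\le\delta$;
\item[(Dec)] $V$ is $C^3$ on $[1+\delta,\infty)$, with $|V^{(j)}(r)|\le\delta r^{-30}$ there for $0\le j\le3$.
\end{description}
\end{minipage}}\end{center}
\medskip

\noindent Let $\omega=e^{i\pi/3}$, and let $\LL=\mathbb Z+\omega\mathbb Z$ be the triangular lattice. Two observations are in order.
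\begin{itemize}
\item For any $\delta$, the Lennard-Jones and Morse potentials
\begin{equation}\label{eq:examples}
V(r)=r^{-2p}-2r^{-p},\qquad V(r)=e^{-2p(r-1)}-2e^{-p(r-1)}
\end{equation}
satisfy the assumptions for all large $p$. Indeed, $\kappa=2p^2$ and $V'''=O(p^3)$ on the interval in \textbf{(Reg)}, and \textbf{(Well)} follows from $(1-e^{-x})^2\ge\frac14\min\{x^2,1\}$. Ground states exist because these potentials are negative at infinity \cite{BL15}.
\item For small $\delta$, the lattice energy $t\mapsto\sum_{\xi\in\LL\setminus\{0\}}V(t|\xi|)$ has slope $O(\delta)$ at $1$, and second derivative at least $\kappa$ for $|t-1|\le\frac1{2\kappa}$. It therefore has a unique critical point $r_*$ in this interval, and $r_*=1+O(\delta/\kappa)$.
\end{itemize}

\subsection{Main results}\label{sec:results}
A \emph{perfect crystal} is a set $A=\LL\cap\Omega_A$, where $\Omega_A$ is the closed region bounded by a simple cycle of unit lattice edges. Its bonds are the unit edges in $\Omega_A$, and the depth of $a\in A$ is $d(a)=1+\dist(a,\partial\Omega_A)$.

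Theorem~\ref{thm:main} states that if $\delta$ is smaller than an absolute constant, then for \emph{every} $N\ge3$ every ground state is, up to a rigid motion, the image $y(A)$ of a perfect crystal under a map satisfying
\begin{equation}\label{eq:main1}
|y(a)-y(a')-r_*(a-a')|\le C\frac\delta\kappa|a-a'|,\qquad |y(a)-r_*a|\le C\frac\delta\kappa\log N .
\end{equation}
The deformation is a boundary layer. If $\nabla y$ is the gradient of the piecewise affine interpolant, then for all $a\in A$ and all bonds $\{a,a'\}$,
\begin{equation}\label{eq:main2}
\int_{\Omega_A\cap\{|x-a|\le d(a)/2\}}|\nabla y-r_*I|^2\le C\frac{\delta^2}{\kappa^2},\qquad
\big||y(a)-y(a')|-r_*\big|\le C\frac\delta\kappa\,\frac{\log(1+d(a))}{d(a)} .
\end{equation}
Here $C$ is an absolute constant. In particular, seen from \emph{any} sequence of particles whose depth tends to infinity, ground states converge locally to $r_*\LL$, up to rotations. All of this applies to the potentials \eqref{eq:examples} for $p\ge p_0$, with $p_0$ independent of $N$.

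The proof compares a ground state $X$ with a perfect crystal built for the purpose. In \S\ref{sec:perfect} we solve the boundary layer problem on perfect crystals with arbitrarily stepped surfaces, and split the equilibrium stress into localised, self-balanced pieces. In \S\ref{sec:leading} we show that $X$ is close to a single hexagonal grain. In \S\ref{sec:higher} we measure its remaining imperfections by a number $\nu$. By editing its boundary in $O(\nu)$ places we obtain a perfect crystal $A$ with exactly $N$ particles, which regains, up to rounding, two thirds of the bonds lost at defects. In \S\ref{sec:comparison} we show that the long-range and relaxation energies can favour $X$ over $A$ by at most $O(\delta\nu)$. No error term depends on $N$, and this is what excludes the last defect.

\subsection{Discussion and conclusion}

We now comment on the relation to earlier work and on the limits of the result.
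\smallskip

\emph{Comparison with \cite{HR80} and \cite{The06}}. For each fixed $N$, crystallisation follows by compactness from the sticky disc theorem \cite{HR80}, with a threshold for $\delta$ which depends on $N$. Estimates of the type in \cite{The06} are uniform in $N$, but leave room for a number of defects of order $\sqrt N$. Our result is both uniform and exact. It cannot be improved to $X\subset r_*\LL$: already for $N=4$, the Lennard-Jones ground state is a rhombus whose angle differs from $\pi/3$ \cite{Luo26}.

\emph{Comparison with \cite{HHM16}}. As in that paper, we write the energy in terms of strain, and split it into a coercive remainder and a linear term which represents a surface stress. In the plane the strains obey compatibility conditions, and the surface is an unknown staircase. Surface relaxation in two dimensions was studied in \cite{The11} for a mass-spring model, where the lattice is prescribed.

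\emph{Origins of the tools}. The separation argument and the idea of expressing long distances through bond lengths come from \cite{The06}, and the count \eqref{eq:euler} is a variant of the decomposition in \cite{DF18}. In \S\ref{sec:perfect}, compatibility is expressed by angle deficits as in \cite{Reg61}, and the multiplier is Maxwell's discrete Airy function. Lemma~\ref{lem:linear} is a discrete relative of the Agmon--Miranda maximum principle; its proof uses hole filling \cite{Wid71} and the translation method of \cite{Sav98}. The forms in \S\ref{sec:forms} are modelled on the entropies of \cite{DKMO01}, and \eqref{eq:wente} is an estimate of Wente type.

\emph{What remains open}. We do not compute the threshold for $\delta$, and the classical exponent $p=6$ is not covered. The proof is specific to two dimensions.
\smallskip

In conclusion, for steep potentials the tail may influence the shape of a planar cluster and deform its surface, but it never produces a defect.

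The paper is organised in the order of the sketch in \S\ref{sec:results}, after some preliminary estimates in \S\ref{sec:structure}. The main theorem is stated and proved in \S\ref{sec:main}.

\section{Structure of the energy and key estimates}\label{sec:structure}

\subsection{Notation and preliminaries}
Throughout, $\delta$ is small and $\alpha:=\sqrt\delta$. The constants $c$, $C$ and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute. We write $\BB(x,r)$ for a disc and $z\times v=\operatorname{Im}(\bar zv)$. Bonds are located at their midpoints, $(\cdot,\cdot)$ is the $\ell^2$ product, and $\|\cdot\|_U$ is the $\ell^2$ norm over the sites or bonds in $U$.

We replace $V$ by $V(r_*\,\cdot)/|V(r_*)|$. Thus $r_*=1$ and $V(1)=-1$, while \textbf{(Sing)} and \textbf{(Dec)} hold with $2\delta$ in place of $\delta$. We set
\[
\mu:=\tfrac12\sum_{\xi\ne0}V(|\xi|),\qquad W(t):=V(1+t)+1,\qquad \phi(t,s):=W(t)-W(s)-W'(s)(t-s).
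\]

\begin{lem}[Lower bound on $\phi$]\label{lem:phi}
If $|t|\le\alpha$ and $|s|\lesssim\delta/\kappa$, then
\[
\phi(t,s)\gtrsim\min\{\kappa(t-s)^2,|t-s|\}\gtrsim(t-s)^2/\alpha .
\]
If moreover $|t|>2\delta$, then $\phi(t,s)\ge1-C\delta$.
\end{lem}

\begin{proof}
We may argue with the original $V$, since the rescaling moves $t$ and $s$ by $O(\delta/\kappa)$. For $|t|\le\frac1{2\kappa}$ we use $V''\ge\kappa/2$. For larger $|t|$ we have $W(t)\gtrsim|t|$, whereas $W(s)\lesssim\delta^2/\kappa$ and $|W'(s)|\lesssim\delta$. Finally, $W(t)\ge1-\delta$ for $|t|\ge\delta$.
\end{proof}

Distances in a ground state $X$ exceed $1-2\delta$. To see this, let $n$ be the largest number of particles in a disc of radius $\frac14$. Dispersing these particles to infinity cannot lower the energy, so $n(n-1)/(4\delta)\le Cn^2$, which forces $n=1$. A particle with a neighbour within $1-2\delta$ would then have energy at least $1/(2\delta)-C>0$, and could be removed to infinity with profit.

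A \emph{bond} is a pair at distance at most $1+\alpha$, and its \emph{strain} $e_b$ is its length minus $1$. The bond graph is planar, and each of its $3$-cycles bounds a face, which we call a triangle. Let $k_\infty$ and $k_f$ be the numbers of sides of the unbounded face and of a bounded face $f$, counted with multiplicity, and let $n_c$ be the number of components. Euler's formula gives
\begin{equation}\label{eq:euler}
\PP:=3N-\#\{\text{bonds}\}=k_\infty+\sum_f(k_f-3)+3n_c .
\end{equation}
A particle is \emph{regular} if it is surrounded by triangles, necessarily six. There are $O(\PP)$ irregular particles.

Suppose that $\BB(x,r)$, with $x\in X$ and $r\ge C$, contains no irregular particle. Laying its triangles on the lattice one after another defines a piecewise affine map whose gradient is within $O(\alpha)$ of the rotations. By lifting segments, we see that this map has a $(1+C\alpha)$-bi-Lipschitz inverse on a lattice disc of radius $r/2$. We call it a \emph{bulk chart}. It gives a meaning to the particle $x+\xi$ for $\xi\in\LL$ with $|\xi|\le r/2$.

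\subsection{Reformulation in terms of strain}
A \emph{chain} for a pair $\pi=(a,a+\xi)$ is a sequence of $O(|\xi|)$ distinct lattice triangles which leads from $a$ to $a+\xi$, consecutive triangles sharing a side. The \emph{canonical} chain consists of the triangles met by the segment from $a$ to $a+\xi$ after an infinitesimal shift to its left. Given numbers $|g_b|\le\alpha$, we rebuild the chain with side lengths $1+g_b$, and let $\ell_\pi(g)$ be the resulting distance between its ends. The partial derivatives of $\ell_\pi^2$ of order at most three are $O(|\xi|^2)$.

Let $\tilde V$ be a $C^3$ extension of $V|_{[1+2\delta,\infty)}$ to $[0,\infty)$ with $C^3$ norm $O(\delta)$. We define $F_\pi(g)$ as $\tilde V(\ell_\pi(g))$, multiplied by a smooth cut-off which equals $1$ for $\ell_\pi\ge|\xi|/2$ and $0$ for $\ell_\pi\le|\xi|/4$. Then $F_\pi$ and its derivatives of order at most three are $O(\delta|\xi|^{-27})$.

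Now consider a ground state or a perfect crystal. Let $\Pi$ be a family of ordered non-bonded pairs, each joined within the configuration by a copy of a lattice chain, and at a distance between $|\xi|/2$ and $2|\xi|$. We set
\[
J(g):=\sum_bW(g_b)+\tfrac12\sum_{\pi\in\Pi}F_\pi(g)-\tfrac N2\sum_{|\xi|>1}V(|\xi|).
\]
In a ground state, $F_\pi(e)$ is the energy of the pair $\pi$. Hence
\begin{equation}\label{eq:split}
E(X)=\mu N+\PP+J(e)+\tfrac12\sum_{\text{non-bonded }(x,y)\notin\Pi}V(|x-y|).
\end{equation}
A given bond lies in the chains of $O(r^4)$ pairs with $|\xi|\asymp r$. Therefore pairs with $|\xi|\ge r$ contribute $O(\delta r^{-20})$ to $\partial_bJ$, and the Hessian of $\sum_\pi F_\pi$ has norm $O(\delta)$ on $\ell^2$. It follows that
\begin{equation}\label{eq:convex}
J(g')\ge J(g)+(\nabla J(g),g'-g)+\sum_b\phi(g'_b,g_b)-C\delta\|g'-g\|^2
\end{equation}
whenever $|g'|\le\alpha$ and $|g|\lesssim\delta/\kappa$.

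For a function $g$ on bonds, $\nabla g$ denotes its differences between opposite sides of a rhombus formed by two triangles. On the right-hand side of pointwise estimates, $|g|$, $|\nabla g|$ and similar expressions stand for maxima over a bounded neighbourhood. The next lemma says that in the bulk, the tail only modifies the spring constant.

\begin{lem}[Stress--strain relation]\label{lem:stress}
Let $r(\cdot)\ge1$ be $1$-Lipschitz and equal to $1$ at all irregular particles. Suppose that, for a small fixed $c$, the family $\Pi$ contains all pairs $(x,x+\xi)$ with $1<|\xi|\le c\,r(x)$, with their canonical chains. Then each particle $x$ contributes $O(\delta r(x)^{-10})$ to $J(0)$. Moreover, for $|g|\le\frac1{4\kappa}$,
\[
\nabla J(g)=\kappa_*g+\RR(g),\qquad \kappa_*:=\tfrac16\sum_{\xi\ne0}V''(|\xi|)|\xi|^2\asymp\kappa,
\]
where
\begin{equation}\label{eq:residual}
|\RR_b(g)|\lesssim\delta r(b)^{-10}+\kappa^2|g|^2(b)+\delta\sum_{|b'-b|\le r(b)/2}\frac{|\nabla g|(b')}{(1+|b'-b|)^{10}} .
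\end{equation}
\end{lem}

\begin{proof}
The claim about $J(0)$ follows from \textbf{(Dec)}. If $r(b)\lesssim1$, then \eqref{eq:residual} holds because $W'(0)$, $W''(0)-\kappa_*$ and the contribution of $\Pi$ are all $O(\delta)$.

Otherwise, let $\bar g=(\bar g_0,\bar g_1,\bar g_2)$ be the values of $g$ on a triangle containing $b$. We regard $\bar g$ as the strain on $\LL$ which equals $\bar g_j$ on all bonds parallel to $\omega^j$. In $\partial_bJ(g)$ we discard the pairs longer than a small multiple of $r(b)$, replace $g$ by $\bar g$, and then add all long pairs of the infinite lattice. The errors are bounded by the first and third terms of \eqref{eq:residual}.

The strain $\bar g$ is realised by a linear map, so $\ell_\pi(\bar g)^2=|\xi|^2+\xi\cdot S\xi$, where $S$ is the symmetric matrix with $\omega^j\cdot S\omega^j=2\bar g_j+\bar g_j^2$. By translation invariance, what we have obtained is the derivative, with respect to the component of $\bar g$ belonging to $b$, of
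\[
\mathcal W(\bar g)=\tfrac12\sum_{\xi\ne0}U(|\xi|^2+\xi\cdot S\xi),\qquad U(r^2):=V(r).
\]
The term linear in $S$ vanishes, by symmetry and because $r_*=1$ means $\sum_\xi|\xi|V'(|\xi|)=0$. The function $(\xi\cdot S\xi)^2$ is a trigonometric polynomial of degree four in $\arg\xi$. Hence its sum over the six rotations $\omega^j\xi$ does not depend on $\arg\xi$, and equals $2|\xi|^4\sum_{j=0}^2(\omega^j\cdot S\omega^j)^2$. Thus the Hessian of $\mathcal W$ at $0$ is $\kappa_*I$. Its third derivatives are $O(\kappa^2)$, and \eqref{eq:residual} follows.
\end{proof}

We shall use the theorem of Harborth, Heitmann and Radin \cite{Har74,HR80} in the following form. Among $N\ge3$ points with mutual distances at least $1$, the largest number of unit distances is $\lfloor3N-\sqrt{12N-3}\rfloor$, and the unit distance graph of every maximiser is congruent to the bond graph of a perfect crystal.

\begin{lem}[A priori bounds]\label{lem:apriori}
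Ground states satisfy $\PP\le(1+C\delta)(\sqrt{12N}+1)$ and $\|e\|^2\lesssim\alpha\sqrt N$.
\end{lem}

\begin{proof}
Let $r-1$ be the distance to the irregular particles, and let $\Pi$ consist of the pairs required in Lemma~\ref{lem:stress}. Since $\sum_xr(x)^{-10}\lesssim\PP$, both $J(0)$ and the last term of \eqref{eq:split} are $O(\delta\PP)$, and $\|\nabla J(0)\|^2\lesssim\delta^2\PP$. By \eqref{eq:convex} and Lemma~\ref{lem:phi},
\[
E(X)-\mu N\ge(1-C\delta)\PP+c\|e\|^2/\alpha .
\]
A lattice set with the largest number of unit distances shows that the left-hand side is at most $(1+C\delta)(\sqrt{12N}+1)$.
\end{proof}

\subsection{Cells}\label{sec:cells}
Let $R$ be large. A \emph{polar graph} is a curve $|z|=f(\arg z)$ with $R/2\le f\le2R$ and $|f'|\lesssim R$. Consider a Jordan polygon which follows a polar graph within distance $O(1)$, and which is chord-arc: any two of its points are joined by an arc of length comparable to their distance. Any two points of the region it encloses are then joined inside that region by a path of comparable length.

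The \emph{cells} of such a curve are the maximal dyadic squares $Q$ of side $\rho_Q\ge2$ at distance at least $1000\rho_Q$ from it, together with unit squares filling the rest of the plane. We write $tQ$ for the disc of radius $t\rho_Q$ about the centre of $Q$. The discs $100Q$ have bounded overlap, and
\begin{equation}\label{eq:count}
\text{a disc of radius $r$ meets $O(1+r/\rho)$ cells of side $\rho$.}
\end{equation}
A cell inside the curve is \emph{deep} if $\rho_Q\ge C_0$, where $C_0$ is a large constant. Its \emph{ancestors} are the cells $Q'$ met by the segment from its centre to $0$. They satisfy $\rho_{Q'}\ge2$ and $\rho_{Q'}\gtrsim\rho_Q+\dist(Q,Q')$, and there are $O(1)$ of each size.

We measure decay into the bulk by
\[
[g]_s:=\sup_Q\rho_Q^s\|g\|_Q,\qquad \nn g:=[g]_0+[\nabla g]_1 .
\]
Differences are bounded operators, so $\nn g\lesssim[g]_1$. Ladyzhenskaya's inequality gives
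\begin{equation}\label{eq:lady}
[\,|g|\,|g'|\,]_1\lesssim\nn g\nn{g'},\qquad \sup_Q|g|\lesssim\rho_Q^{-1/2}\nn g .
\end{equation}
We also use geometric rigidity \cite{FJM02}: for any $H^1$ map $y$ on a disc there is a rotation $O$ with $\|\nabla y-O\|_{L^2}\lesssim\|\dist(\nabla y,SO(2))\|_{L^2}$.

\section{Boundary layers in a perfect crystal}\label{sec:perfect}

We call a perfect crystal $A$ \emph{admissible} if its boundary lies in $\{R/2\le|z|\le2R\}$, winds once around $0$, and all of its edges, with at most one exception, increase $\arg z$ by at least $1/(8R)$. Such a boundary is a curve as in \S\ref{sec:cells}. We call its cells \emph{patches} and denote them by $K$. We write $P(A)$ for its number of edges, and $d=1+\dist(\cdot,\partial\Omega_A)$.

Let $J_A$ be the functional $J$ for the family of \emph{all} non-bonded pairs of $A$. We use the canonical chain whenever it lies in $\Omega_A$, and any chain in $\Omega_A$ otherwise. Lemma~\ref{lem:stress} applies with $r=d$.

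\subsection{Compatibility and the stress function}
Let $\VV$ be the space of real functions on $\LL$ which vanish outside the interior vertices of $A$. We extend strains by zero. Let $\vartheta_{a,T}(g)$ be the angle at $a$ of the triangle $T$ rebuilt with sides $1+g_b$, and set
\[
G(\psi,g):=\sum_T\sum_{a\in T}\psi(a)\big(\vartheta_{a,T}(g)-\tfrac\pi3\big),\qquad S(\psi,g):=\nabla_gG(\psi,g),\qquad M\psi:=S(\psi,0).
\]
A strain $g$ is \emph{flat} if the angles at each interior vertex sum to $2\pi$, that is, if $G(\cdot,g)=0$ on $\VV$. For a bond $b=\{a,a'\}$ with opposite vertices $q$ and $q'$, the cosine rule gives
\[
(M\psi)_b=\tfrac2{\sqrt3}\big(\psi(q)+\psi(q')-\psi(a)-\psi(a')\big).
\]
These are the three mixed second differences of $\psi$. Every pure second difference is, up to sign, a sum of two of them, so $|M\psi|$ and $|\nabla^2\psi|$ bound each other locally.

Since the angles of a triangle sum to $\pi$, the contribution of $T$ to $G$ has the form $\pm\nabla\psi|_T\cdot\Theta(g|_T)$. Here $\Theta$ is a fixed smooth function with $\Theta(0)=0$, and the sign is opposite for adjacent triangles. Grouping adjacent triangles, we obtain
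\begin{align}
|S(\psi,g)-M\psi|&\lesssim|\nabla^2\psi||g|+|\nabla\psi||\nabla g|,\label{eq:G1}\\
|G(\psi,g)-(M\psi,g)|&\lesssim\textstyle\sum\big(|\nabla^2\psi||g|^2+|\nabla\psi||g||\nabla g|\big),\label{eq:G2}\\
|G(\psi,g')-G(\psi,g)-(S(\psi,g),g'-g)|&\lesssim\textstyle\sum|\nabla\psi||g'-g|^2.\label{eq:G3}
\end{align}

\subsection{The linear problem}
We write $\|\psi\|_*:=\sup|\nabla\psi|+\nn{\nabla^2\psi}$. It is essential that the bound on $\nabla\psi$ below contains no logarithm.

\begin{lem}[Linear estimate]\label{lem:linear}
Let $L$ be a linear functional on $\VV$ with $|L(v)|\le\sum(f_2|\nabla^2v|+f_1|\nabla v|)$, where $[f_2]_1+[f_1]_{3/2}\le1$. Then the solution $\psi\in\VV$ of $(M\psi,Mv)=L(v)$ for all $v\in\VV$ satisfies $\|\psi\|_*\lesssim1$.
\end{lem}

\begin{proof}
A disc or dyadic annulus of radius $r\ge C$ centred on $\partial\Omega_A$ contains a disc of comparable radius outside $\Omega_A$. On such sets we therefore have the Friedrichs inequality
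\begin{equation}\label{eq:fried}
r^{-2}\|v\|+r^{-1}\|\nabla v\|\lesssim\|\nabla^2v\|,\qquad v\in\VV .
\end{equation}
Fix a patch $K_0$ of side $\rho_0$ and a nearest boundary point $x_0$. Let $\ell$ be a linear functional with $|\ell(v)|\le\sum_{j=0}^2\rho_0^{j-2}\|\nabla^jv\|_{10K_0}$, and let $u\in\VV$ solve $(Mu,Mv)=\ell(v)$. Then $\|\nabla^2u\|\lesssim1$ and $\ell(\psi)=L(u)$. We first show that $|L(u)|\lesssim1$.

\emph{Step 1: decay away from $x_0$.} Let $I(r)$ be the sum of $|\nabla^2u|^2$ outside $\BB(x_0,r)$. For $r\ge C\rho_0$ we test with $\zeta u$, where $\zeta$ is a cut-off which vanishes on $\BB(x_0,r)$ and equals $1$ outside $\BB(x_0,2r)$. By \eqref{eq:fried}, this gives $I(4r)\le C(I(r/2)-I(4r))$. Iterating, we find $I(r)\lesssim(\rho_0/r)^{2\gamma}$ for some $\gamma>0$.

\emph{Step 2: energy in a thin layer.} Let $x\in\partial\Omega_A$, $\rho\ge1$ and $C\rho\le r\le cR$, and suppose that $\BB(x,4r)$ is disjoint from $20K_0$. Choose $k\in\LL$ within $O(1)$ of a large constant multiple of $\rho x/|x|$. Then $u_k:=u(\cdot+k)$ vanishes near every point of $\BB(x,3r)$ which lies outside $\Omega_A$ or has $d\le\rho$. Let $\zeta$ be a cut-off between $\BB(x,2r)$ and $\BB(x,3r)$. The function $\zeta(u_k-u)$ belongs to $\VV$, and testing with it yields
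\[
\sum\zeta(Mu_k-Mu)^2=\sum\zeta\big((Mu_k)^2-(Mu)^2\big)+2\big(Mu,[M,\zeta](u_k-u)\big).
\]
In the first term on the right we move the shift onto $\zeta$. The commutator is bounded by $r^{-1}|\nabla(u_k-u)|+r^{-2}|u_k-u|$. With \eqref{eq:fried}, both terms are $O(\rho/r)\|\nabla^2u\|^2_{\BB(x,4r)}$. Since $Mu_k$ vanishes where $d\le\rho$, the same bound holds for $\|\nabla^2u\|^2_{\BB(x,r)\cap\{d\le\rho\}}$.

Let $\mathcal A_r$ be the set where $\rho_0+|x-x_0|\asymp r$. Covering $\mathcal A_r\cap\partial\Omega_A$ by $O(1)$ such discs and using Step 1, we obtain
\[
\|\nabla^2u\|^2_{\mathcal A_r\cap\{d\le\rho\}}\lesssim\frac\rho r\Big(\frac{\rho_0}r\Big)^{2\gamma}\qquad\text{for all }\rho\ge1;
\]
when $\rho\gtrsim r$ this follows from Step 1 alone.

\emph{Step 3: summation.} By \eqref{eq:fried}, $|L(u)|\lesssim\sum_K\rho_K^{-1/2}\|\nabla^2u\|_{CK}$. For each dyadic $\rho$ there are $O(1)$ patches of side $\rho$ within $O(\rho)$ of $x_0$, and together these contribute $O(\sum_\rho\rho^{-1/2})$. We group the others by their side $\rho$ and by the dyadic $r$ with $CK\subset\mathcal A_r$. By \eqref{eq:count} a group has $O(r/\rho)$ members, so by the Cauchy--Schwarz inequality it contributes $O(\rho^{-1/2}(\rho_0/r)^\gamma)$. Hence $|L(u)|\lesssim1$. As $\ell$ was arbitrary,
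\[
\rho_0^{j-2}\|\nabla^j\psi\|_{10K_0}\lesssim1,\qquad j=0,1,2 .
\]

\emph{Step 4: third differences.} If $\rho_0\lesssim1$ we are done, so let $K_0$ be a large patch in $\Omega_A$. For $v$ supported in $5K_0$, a first difference $\psi'$ of $\psi$ satisfies
\[
|(M\psi',Mv)|\lesssim\rho_0^{-1}\|\nabla^3v\|+\rho_0^{-3/2}\|\nabla^2v\|\lesssim\rho_0^{-1}\|\nabla^2v\|.
\]
Testing with $\zeta^2\psi'$ gives the Caccioppoli inequality
\[
\|\nabla^2\psi'\|_{2K_0}\lesssim\rho_0^{-1}+\rho_0^{-1}\|\nabla\psi'\|_{9K_0}+\rho_0^{-2}\|\psi'\|_{9K_0}\lesssim\rho_0^{-1}.
\]
The embedding $H^2\subset L^\infty$ now bounds $\nabla\psi$ on $K_0$.
\end{proof}

\subsection{The nonlinear problem}
Let $(\chi_K)$ be a smooth partition of unity, with $\chi_K$ supported in the disc $1K$ and $|\nabla^j\chi_K|\lesssim\rho_K^{-j}$ for $j\le3$.

\begin{prop}[Boundary layer]\label{prop:layer}
On every admissible $A$ there is a flat strain $e^A$ with $\nn{e^A}\lesssim\delta/\kappa$ and the following properties.
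\begin{enumerate}[label=(\roman*)]
\item It is the strain of a map $y$ which satisfies \eqref{eq:main1} and \eqref{eq:main2} with $N=\#A$, and
\begin{equation}\label{eq:upper}
E(y(A))\le\mu\,\#A+P(A)+3+J_A(e^A).
\end{equation}
\item We have $\nabla J_A(e^A)=\sum_KS_K$, where $S_K$ is supported in $3K$ and $\nn{S_K}\lesssim\delta$. If $|g|\le\alpha$ and $g$ is flat at the interior vertices in $1K$, then
\begin{equation}\label{eq:atom}
|(S_K,g-e^A)|\lesssim\delta\|g-e^A\|_{5K}^2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We look for $\psi\in\VV$ and a flat $g$ with $\nabla J_A(g)=S(\psi,g)$. Given $(\psi,g)$ with $\|\psi\|_*+\kappa\nn g\le C_*\delta$, put $f:=S(\psi,g)-M\psi-\RR(g)$, and define $(\hat\psi,\hat g)$ by
\[
\kappa_*\hat g=M\hat\psi+f,\qquad (Mv,\hat g)=(Mv,g)-G(v,g)\quad\text{for all }v\in\VV .
\]
By \eqref{eq:residual}, \eqref{eq:lady} and \eqref{eq:G1}, $[f]_1\lesssim\delta+C_*^2\delta^2$. Eliminating $\hat g$ and using \eqref{eq:G2}, we see that $\hat\psi$ solves the problem in Lemma~\ref{lem:linear} with $f_2\lesssim|f|+\kappa|g|^2$ and $f_1\lesssim\kappa|g||\nabla g|$. By \eqref{eq:lady} again,
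\[
\|\hat\psi\|_*+\kappa\nn{\hat g}\lesssim\delta+C_*^2\delta^2 .
\]
For $C_*$ large and $\delta$ small, Brouwer's theorem gives a fixed point $(\psi,e^A)$, which is the required solution.

Since $|\psi|\lesssim\delta d$, we have $\|\chi_K\psi\|_*\lesssim\delta$. Set $S_K:=S(\chi_K\psi,e^A)$. Then $\nn{S_K}\lesssim\delta$ by \eqref{eq:G1}. Both $G(\chi_K\psi,g)$ and $G(\chi_K\psi,e^A)$ vanish, so \eqref{eq:atom} follows from \eqref{eq:G3}. This proves (ii).

As $\Omega_A$ is simply connected, the flat strain $e^A$ is realised by an orientation preserving piecewise affine map $y$. On each patch in $\Omega_A$ of side at least $2$, rigidity gives a rotation $O_K$ with $\|\nabla y-O_K\|_{L^2(10K)}\lesssim\delta/\kappa$. The rotations of adjacent patches differ by $O(\delta/(\kappa\rho_K))$. We normalise the rotation at the origin to $I$, and sum over the ancestors to get $|O_K-I|\lesssim\delta/(\kappa\rho_K)$ for deep $K$. Every other triangle is joined to a deep patch by $O(1)$ triangles. Hence $\|\nabla y-I\|_{L^2(10K\cap\Omega_A)}\lesssim\delta/\kappa$ for all $K$, which is the first bound in \eqref{eq:main2}.

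In particular $|\nabla y-I|\lesssim\delta/\kappa$ everywhere, and integrating along paths in $\Omega_A$ gives the first bound in \eqref{eq:main1}. By Poincar\'e's inequality, the means of $y-\mathrm{id}$ over adjacent patches, or over consecutive dyadic squares within a patch, differ by $O(\delta/\kappa)$. This gives the second bound in \eqref{eq:main1} after a translation. In the same way, the means of $e^A$ over consecutive dyadic squares in $K$ differ by $O(\delta/(\kappa\rho_K))$, which gives the second bound in \eqref{eq:main2}.

Finally, by \eqref{eq:main1}, a non-bonded pair with $|\xi|>1$ has energy $F_\pi(e^A)$. If $A$ has a non-bonded pair with $|\xi|=1$, its energy is close to $-1$, and is thus less than $F_\pi(e^A)$. With \eqref{eq:euler}, this proves \eqref{eq:upper}.
\end{proof}

\section{Geometry of ground states -- Leading order analysis}\label{sec:leading}

From here until the proof of Theorem~\ref{thm:main}, we consider an arbitrary sequence of potentials and ground states $X$ with $\delta\to0$ and $N\to\infty$, and $o(\cdot)$ refers to this sequence. We put $R:=\sqrt{N/3}$, and let $H$ be the hexagon with vertices $\omega^j$. Lemma~\ref{lem:apriori} becomes
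\begin{equation}\label{eq:apriori}
\PP\le(6+o(1))R,\qquad\|e\|^2\lesssim\alpha R .
\end{equation}

\subsection{Almost closed forms}\label{sec:forms}
In the presence of defects, the orientation of the lattice is defined only modulo $\pi/3$. We control it through forms which respect this symmetry. For a triangle $T$, let $e_T$ be the largest $|e_b|$ on its sides, and let $\theta_T$ be the direction of one of them.

\begin{lem}\label{lem:form}
Let $f:\mathbb R\to\mathbb C$ be smooth, with $f(\theta+\frac\pi3)=\omega f(\theta)$, and set $\beta_f(re^{i\theta}):=f(\theta)-if'(\theta)\log r$. Then $\beta_f$ is odd, and its sum over the oriented sides of a triangle $T$ is $O_f(e_T^2)$.
\end{lem}

\begin{proof}
Oddness follows from $\omega^3=-1$. Write the sides as $v_j=\omega^{2j}e^{i\theta+z_j}$ with $|z_j|\lesssim e_T$. From $\sum v_j=0$ we get $\sum\omega^{2j}z_j=O(e_T^2)$. Taylor's theorem gives $\beta_f(v_j)=\omega^{2j}(f(\theta)-if'(\theta)z_j)+O_f(e_T^2)$, and it remains to sum over $j$.
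\end{proof}

For a smooth, real, $\frac\pi3$-periodic function $g$, let $g_X$ equal $g(\theta_T)$ on each triangle and $0$ elsewhere. A bond is \emph{free} if it is a side of exactly one triangle. We then write $n_b$ for its outer normal; the direction of any bond is denoted by $\theta_b$. For compactly supported $\zeta\in W^{1,3}$,
\begin{equation}\label{eq:weak}
\Big|\int g_X\nabla\zeta-\sum_{b\text{ free}}g(\theta_b)n_b\int_b\zeta\Big|\lesssim_g\sum_T\big(e_T^2\sup_T|\zeta|+e_T\operatorname*{osc}_T\zeta\big)+\alpha\sum_{b\text{ free}}\sup_b|\zeta| .
\end{equation}
Indeed, $\int_T\nabla\zeta=-i\sum_bv_b(\zeta_b-\zeta_T)$, where $v_b$ are the oriented sides and $\zeta_b$, $\zeta_T$ are mean values. With $f(\theta)=g(\theta)e^{i\theta}$ we have $g(\theta_T)v_b=\beta_f(v_b)+O_g(e_T)$. After this substitution, the terms with $\zeta_T$ are estimated by Lemma~\ref{lem:form}, and those with $\zeta_b$ cancel unless $b$ is free.

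\subsection{The macroscopic shape}
Let $|\cdot|_H$ be the norm with unit ball $H$, so that $|v|\le|v|_H\le\frac2{\sqrt3}|v|$. Wulff's inequality \cite{FM91} states that the boundary of a set of area $t^2|H|$ has $H$-length at least $6t$, with equality only for translates of $tH$. By the coarea formula, $\int|i\nabla u|_H\ge6|H|^{-1/2}\|u\|_{L^2}$ for compactly supported $u$.

\begin{prop}[Single grain]\label{prop:macro}
After rigid motions, all but $o(R^2)$ triangles have $\theta_T=o(1)$ modulo $\frac\pi3$. The boundary of the unbounded face contains a simple cycle $\Gamma$ with $P=(6+o(1))R$ edges. Parametrised anticlockwise by the number of edges, $\Gamma/R$ converges to $\partial H$, uniformly and with derivatives converging in $L^1$.
\end{prop}

\begin{proof}
Fix a small $\eta$. Take a smooth partition of unity $(g_j)$ on $\mathbb R/\frac\pi3\mathbb Z$, with $g_j$ supported within $\eta$ of an angle $\theta_j$, and with $\sum g_j^2=1$ outside a set of measure $O(\eta)$. By averaging over translates of the partition, we may assume that $O(\eta R^2)$ triangles have $\theta_T$ in that set. In the rest of the proof we omit errors of size $O(\eta)+o(1)$.

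Let $a_j:=\|(g_j)_X\|_{L^2}^2/|RH|$. There are $2N-O(R)$ triangles, so $\sum a_j=1$. Let $6Rp_j$ be the sum of $g_j(\theta_b)$ over the sides of the unbounded face, and let $6Rq_j$ be the same sum over the sides of the bounded non-triangular faces. Put $p:=\sum p_j$ and $6R\Delta:=\sum_f(k_f-3)$. By \eqref{eq:euler} and \eqref{eq:apriori},
\[
p+\Delta\le1,\qquad\sum q_j\le4\Delta .
\]

Let $u_j$ be the mollification of $(g_j)_X$ at scale $\sqrt R$. Since $\sum_Te_T\lesssim R\|e\|=o(R^{3/2})$, the total variation of $(g_j)_X$ is $o(R^{3/2})$, and so $\|u_j-(g_j)_X\|_{L^1}=o(R^2)$. For test functions with $|\zeta|\lesssim1$ and $|\nabla\zeta|\lesssim R^{-1/2}$, the right-hand side of \eqref{eq:weak} is $o(R)$. Wulff's inequality for $u_j$ and the hexagon $e^{i\theta_j}H$ therefore gives
\[
\sqrt{a_j}\le p_j+q_j .
\]
Let $a_0$ be the largest $a_j$; the last inequality implies $a_0\gtrsim1$. Rotate so that $\theta_0=0$, and put $m:=p-p_0$. Then
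\[
2(1-\sqrt{a_0})\le\frac{1-a_0}{\sqrt{a_0}}\le\sum_{j\ne0}\sqrt{a_j}\le m+4\Delta-q_0,\qquad m\le1-\Delta-\sqrt{a_0}+q_0 .
\]
Together these give $m\le2\Delta+q_0\le6\Delta$.

The triangles lie in Jordan regions $\Omega_l$ bounded by edge-disjoint cycles on the unbounded face. Applying Wulff's inequality to each of them, we find
\begin{equation}\label{eq:wulff}
1\le\sum_l\big(|\Omega_l|/|RH|\big)^{1/2}\le p_0+\tfrac2{\sqrt3}m\le p+0.155\,m .
\end{equation}
Hence $\Delta\le0.155\,m$, and so $m\le0.93\,m$. It follows that $m$, $\Delta$, $1-p$ and $1-a_0$ are all $O(\eta)+o(1)$.

We now let $\eta\to0$ slowly along the sequence, which proves the first claim. Since \eqref{eq:wulff} is asymptotically an equality, one of the regions has area $(1+o(1))|RH|$. Its boundary $\Gamma$ has $H$-length and number of edges both equal to $(6+o(1))R$. After translation, any uniform limit of $\Gamma/R$ encloses area $|H|$ and has $H$-length at most $6$, so it encloses a translate of $H$, which we centre at $0$. The limit curve has speed at most $1$ and covers $\partial H$ in time $6$. It thus traverses $\partial H$ once at unit speed, and the weak convergence of the derivatives is strong.
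\end{proof}

\section{Geometry of ground states -- Higher order analysis}\label{sec:higher}

\subsection{Counting the imperfections}
Let $\Omega$ be the closed region bounded by $\Gamma$. We measure the defects of the bond graph by
\begin{equation}\label{eq:D}
D:=\PP-P-3=(k_\infty-P)+\sum_f(k_f-3)+3(n_c-1).
\end{equation}
An edge $v$ of $\Gamma$ starting at $z$ is \emph{radial} if $z\times v<|z|/6$. Let $B$ be the number of radial edges. By \eqref{eq:apriori} and Proposition~\ref{prop:macro}, $D+B=o(R)$.

A non-radial edge increases $\arg z$ by at least $1/(7R)$, and no edge decreases it by more than $1.2/R$. We call a vertex of $\Gamma$ \emph{good} if, on every arc which starts or ends there, at most one edge in a hundred is radial. Such an arc with $n$ edges increases $\arg z$ by at least $n/(8R)$. By the Hardy--Littlewood maximal inequality, all but $O(B)$ vertices are good. Joining consecutive good vertices by segments gives a polar graph $\Gamma'$, which bounds a region $\Omega'$. An arc of $\Gamma$ which is replaced in this process is called a \emph{gap}. The gaps have $O(B)$ edges in total.

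There are \emph{defect discs}, with radii at least $1$ and of total radius $O(D+B)$, which cover the bounded non-triangular faces, the part of the bond graph outside $\Omega$, and the convex hulls of the gaps. Outside these discs, $\Omega$ and $\Omega'$ coincide with the union of the triangles.

From now on, $Q$ denotes the cells of $\Gamma'$. We call $Q$ \emph{hot} if $\|e\|_{20Q}^2>\sqrt\alpha$, and define
\[
\nu:=1+D+B+\alpha^{-1/2}\sum_{Q\text{ hot}}\|e\|_{20Q}^2 .
\]
By \eqref{eq:apriori}, $\nu=o(R)$. A bond is \emph{aligned} if its direction is within $\tau$ of a multiple of $\frac\pi3$, and a triangle is aligned if all its sides are. Here $\tau\le10^{-3}$ is an absolute constant, chosen small enough for Lemmas~\ref{lem:exact} and~\ref{lem:charts}.

\begin{lem}[Bad cells]\label{lem:bad}
There is a family of $O(\nu)$ \emph{bad} cells such that no other cell meets a defect disc or a non-aligned bond. The cycle $\Gamma$ has $O(\nu)$ non-aligned edges. There are $o(R)\nu$ non-aligned triangles, and the sum of $e_T^2$ over them is $O(\sqrt\alpha\,\nu)$.
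\end{lem}

\begin{proof}
Call $Q$ of \emph{type one} if it is hot or if $20Q$ meets a defect disc. By \eqref{eq:count} there are $O(\nu)$ such cells.

Let $\Phi$ equal $e^{6i\theta_T}$ on triangles and $0$ elsewhere. For a cell $Q\subset\Omega'$ of side at least $2$, let $\Phi_Q$ be the mean of $\Phi$ on $10Q$, and put
\[
m_Q:=\#\{\text{free bonds in }20Q\}+\|e\|_{20Q}^2+\|e\|_{20Q}.
\]
The sum of $m_Q$ over cells of type one is $O(\nu)$, and $m_Q\lesssim\alpha^{1/4}$ for the others. By Bogovskii's theorem \cite{Bog79}, a function of mean zero and unit $L^3$ norm on $10Q$ is the divergence of some $\zeta\in W_0^{1,3}(10Q)$ with $\|\nabla\zeta\|_{L^3}\lesssim1$. Morrey's inequality gives $|\zeta|\lesssim\rho_Q^{1/3}$ and $\operatorname{osc}_T\zeta\lesssim\|\nabla\zeta\|_{L^3(T)}$. Inserting $\zeta$ in \eqref{eq:weak}, we obtain
\begin{equation}\label{eq:poincare}
\|\Phi-\Phi_Q\|_{L^{3/2}(10Q)}\lesssim\rho_Q^{1/3}m_Q .
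\end{equation}
Hence the means of adjacent cells differ by $O((m_Q+m_{Q'})/\rho_Q)$. At the origin the mean is $1+o(1)$ by Proposition~\ref{prop:macro}. For deep $Q$, therefore,
\begin{equation}\label{eq:tree}
|\Phi_Q-1|\le o(1)+C\sum m_{Q'}/\rho_{Q'},
\end{equation}
where the sum runs over the ancestors of type one.

Call a deep cell of \emph{type two} if $|\Phi_Q-1|>\tau$. By \eqref{eq:count}, a cell $Q'$ is an ancestor of $O(\rho_{Q'}/\rho)$ cells of side $\rho$. Thus \eqref{eq:tree} shows that there are $O(\nu/\rho)$ cells of type two and side $\rho$. In total there are $O(\nu)$ of them, their sides are $O(\nu)$, and their area is $O(\nu^2)$.

We declare bad the cells of both types, and the cells of side less than $C_0$ within a large constant distance of them. If $Q$ is deep and not bad, rigidity for a bulk chart shows that $\Phi=\Phi_Q+O(\alpha^{1/4})$ on every triangle in $5Q$. The sides of these triangles are thus within $\tau/2$ of the lattice directions. A bond meeting any other cell which is not bad is joined to such a deep cell by $O(1)$ triangles, and so it is aligned too.

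The edges of $\Gamma$ outside the gaps meet only unit cells, which gives the second claim. The bound on $\sum e_T^2$ follows from the definitions of hot cells and of $\nu$. Finally, $|\Phi-1|\ge2\tau$ on a non-aligned triangle. By \eqref{eq:poincare}, a deep cell which is not of type two meets $O(\rho_Q^{1/2}m_Q^{3/2})$ such triangles. Summing over the bad cells, and adding the triangles in defect discs, we find $O(R^{1/2}\nu^{3/2}+\nu^2)=o(R)\nu$ in all.
\end{proof}

\subsection{The comparison crystal}
We now fix $f$ in Lemma~\ref{lem:form} and write $\beta:=\beta_f$. Let $f(\theta)$ be the point of $\partial H$ with argument $\sigma(\theta)$. Here $\sigma(\theta)-\theta$ is smooth, $\frac\pi3$-periodic and bounded by $2\tau$, and $\sigma=0$ on $[-\tau,\tau]$. For an aligned bond $v$, $\beta(v)$ is the nearest unit vector of $\LL$. Since $0.866\le|f|\le1$, every bond satisfies
\begin{equation}\label{eq:beta}
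|\beta(v)|_H\le1+o(1),\qquad|\beta(v)-0.933\,v|\le0.07 .
\end{equation}
Let $c_f$ be the sum of $\beta$ around a face $f\subset\Omega$. It vanishes for aligned triangles. The sides of a face sum to zero, so \eqref{eq:beta} and Lemmas~\ref{lem:form} and~\ref{lem:bad} give
\begin{equation}\label{eq:circ}
\sum_f|c_f|\le0.07\sum_{k_f\ge4}k_f+o(\nu)\le0.28\,D+o(\nu).
\end{equation}

\begin{prop}[Comparison crystal]\label{prop:crystal}
There is an admissible $A$, bounded by a polar graph, with $\#A=N$ and
\begin{equation}\label{eq:perimeter}
P(A)=\big\lceil P+\tfrac13D-0.7B+\tfrac1{100}\nu\big\rceil .
\end{equation}
There is also a monotone map $\Psi:\Gamma'\to\partial\Omega_A$ of degree one, with Lipschitz constant $O(1)$, which takes vertices to vertices. Apart from \emph{edited} edges of total length $O(\nu)$, every edge of $\Gamma'$ is an aligned bond $v$, and $\Psi$ maps it affinely to an edge equal to $\beta(v)$.
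\end{prop}

\begin{proof}
\emph{Step 1: editing the boundary.} We \emph{keep} the aligned edges of $\Gamma$ whose endpoints are good, and drop the other $O(\nu)$ edges, which include all radial ones. The kept edges define a cyclic word in the letters $\beta(v)\in\{\omega^j\}$. The sum of its letters is $O(\nu)$, because $\sum_\Gamma\beta=\sum_fc_f$.

Let $P^*$ be the right-hand side of \eqref{eq:perimeter}. Since $\omega^{-1}-1+\omega=0$, there are integers $n_0,\dots,n_5=O(\nu)$ with
\[
\sum_{\text{kept}}\beta+\sum_jn_j\omega^j=0,\qquad\#\{\text{kept}\}+\sum_jn_j=P^* .
\]
By Proposition~\ref{prop:macro}, there are $(1-o(1))R$ kept edges with letter $\omega^j$ within $o(R)$ of the side of $RH$ with direction $\omega^j$. We double or delete $|n_j|$ of these letters, according to the sign of $n_j$.

The new word describes a closed lattice polygon with $P^*$ edges. Let $\Psi$ map each edge of $\Gamma'$ at constant speed onto the corresponding letters, or to a point if there are none. Since $\sum_\Gamma|\beta(v)-v|=o(R)$, we can place the polygon so that $u:=\Psi-\mathrm{id}$ is $o(R)$. Each letter is close to a non-radial edge, so it increases the argument by at least $1/(8R)$. The polygon is therefore a polar graph, and it bounds an admissible crystal $A$.

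\emph{Step 2: the area.} Let $n_T$ be the number of triangles in $\Omega$, and let $h:=\frac{\sqrt3}2R$. We claim that
\begin{equation}\label{eq:area}
|\Omega_A|-\tfrac{\sqrt3}4n_T=h\sum_jn_j-\sum_{\text{dropped}}z_b\times\beta(v_b)+\sum_fz_f\times c_f+o(R)\nu ,
\end{equation}
where $z_b$ is the midpoint of $b$ and $z_f$ is the centroid of $f$.

On each triangle $T\subset\Omega$, let $\eta$ be the $\mathbb C$-valued Whitney form whose integral along each side $v$ is $\beta(v)-v$. Its tangential component is constant on each side, and $d\eta$ has constant density $c_T/|T|$. Put $\eta=0$ elsewhere, and regard $\eta$ as a matrix field. On an aligned triangle, $I+\eta$ is the linear map onto a unit lattice triangle. By Lemma~\ref{lem:bad}, and since the defect discs have area $O(\nu^2)$,
\[
\tfrac{\sqrt3}4n_T=|\Omega'|+\int\operatorname{tr}\eta+\int\det\eta+o(R)\nu .
\]
Extend $u$ radially outside $\Omega'$, cutting it off over a distance $1+\sup|u|$. Let $\eta'$ equal $du$ there, and $0$ in $\Omega'$. Then
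\[
|\Omega_A|=\tfrac12\oint_{\Gamma'}\Psi\times d\Psi=|\Omega'|+\oint_{\Gamma'}z\times du-\int\det\eta' .
\]

The form $\gamma:=\eta+\eta'$ is bounded and compactly supported, and $\|\gamma\|_{L^1}=o(R^2)$ by Proposition~\ref{prop:macro}. Its tangential component is continuous across the common side of two triangles in $\Omega$, and across an unedited edge which borders a triangle. Hence $d\gamma$ is a measure of mass $|d\gamma|\lesssim\nu$. Let $\gamma^1,\gamma^2$ be its real components, and let $U^j=\Delta^{-1}\operatorname{div}\gamma^j$. These functions are continuous and bounded by $|x|^{-1}*|\gamma|$. The Hodge decomposition gives $\int\gamma^1\wedge\gamma^2=\int(U^2d\gamma^1-U^1d\gamma^2)$, and so
\begin{equation}\label{eq:wente}
\Big|\int\det\gamma\Big|\lesssim\|\gamma\|_{L^1}^{1/2}\|\gamma\|_{L^\infty}^{1/2}|d\gamma|=o(R)\nu .
\end{equation}
The supports of $\eta$ and $\eta'$ overlap in area $O(\nu^2)$. Thus the left-hand side of \eqref{eq:area} equals $\oint_{\Gamma'}z\times du-\int\operatorname{tr}\eta+o(R)\nu$.

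We apply Stokes' theorem to $z\times\eta$ on each triangle. On the sides of a non-triangular face we replace $z$ by $z_f$, at a cost of $O(k_f^2)$. This gives
\[
\int\operatorname{tr}\eta=\sum_\Gamma z_b\times(\beta(v_b)-v_b)-\sum_fz_f\times c_f+O(\nu^2).
\]
On the other hand, $z\times\omega^j=h+o(R)$ at the doubled and deleted letters, so
\[
\oint_{\Gamma'}z\times du=\sum_{\text{kept}}z_b\times\beta(v_b)+h\sum_jn_j-\sum_\Gamma z_b\times v_b+o(R)\nu .
\]
Subtracting proves \eqref{eq:area}.

\emph{Step 3: the number of particles.} By Euler's formula, $2\#A=\frac4{\sqrt3}|\Omega_A|+P^*+2$ and $2N=n_T+P+O(\nu^2)$. Also $\sum n_j=P^*-P+\#\{\text{dropped}\}$. Hence \eqref{eq:area} becomes
\[
\frac{\#A-N}R=P^*-P+\sum_{\text{dropped}}\Big(1-\frac{z_b\times\beta(v_b)}h\Big)+\sum_f\frac{z_f\times c_f}h+o(\nu).
\]
For $z\in RH$ we have $z\times v\le h|v|_H$ and $|z|\le\frac2{\sqrt3}h$. By \eqref{eq:beta}, each term of the first sum is at least $-o(1)$. For a radial edge it is at least $1-\frac2{\sqrt3}(\frac{0.933}6+0.07)-o(1)>0.7$. By \eqref{eq:circ}, the second sum is at least $-\frac13D-o(\nu)$. Our choice of $P^*$ therefore gives $0\le\#A-N\lesssim R\nu$.

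It remains to remove the surplus. Take $\lceil C\nu\rceil$ letters $\omega$ within $o(R)$ of the corner where the side with direction $\omega$ begins. One after another, move them backwards through the word by adjacent transpositions, to distinct edges within $o(R)$ of the midpoint of the preceding side. On the way, the moving letter makes an angle of at most $\frac\pi3+o(1)$ with $iz$, so the polygon remains an admissible polar graph with $P^*$ edges. Each transposition changes $\#A$ by at most $1$, and each complete move lowers it by $(\frac12+o(1))R$. We stop when $\#A=N$, and redefine $\Psi$ from the final word. Each edge of $\Gamma'$ then carries at most four letters.
\end{proof}

\subsection{Matching between the ground state and the crystal}
Dislocations may prevent a global identification of $X$ with $A$. We first confine this obstruction to a few slip lines.

\begin{lem}[Lattice coordinates]\label{lem:rays}
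There are a map $w:X\cap\Omega\to\LL$ and $O(\nu)$ outward radial half-lines, called \emph{rays}, each carrying a unit vector of $\LL$, with the following properties. At good vertices, $w=\Psi$. Along an aligned bond $v$ in $\Omega$, the increment of $w$ is $\beta(v)$ plus the vectors of the rays crossed, counted with sign.
\end{lem}

\begin{proof}
Consider the graph formed by $\Gamma$ and the aligned bonds in $\Omega$. Assign the increment $\beta$ to aligned bonds, and $0$ to the other edges of $\Gamma$. The circulations around the faces of this graph lie in $\LL$. By \eqref{eq:circ} and Lemma~\ref{lem:bad}, their moduli sum to $O(\nu)$. We cancel them by $O(\nu)$ rays which start at generic points of these faces. The corrected increments then have a primitive $w_0$ with values in $\LL$.

Each ray meets only one of the arcs of $\Gamma$ between consecutive good vertices, and crosses it once when signs are counted. Hence the increments of $\Psi-w_0$ between consecutive good vertices have moduli summing to $O(\nu)$. They add up to zero, so they can be cancelled by adding to $w_0$ a step function of $\arg z$. This amounts to $O(\nu)$ further rays from the origin.
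\end{proof}

Let $Z$ be a set of $O(\nu)$ \emph{marks}, consisting of:
\begin{itemize}
\item the point of $\Gamma'$ in the direction of each ray, and one arbitrary point of $\Gamma'$;
\item points at unit spacing along the edited edges, including their endpoints;
\item a nearest point of $\Gamma'$ to each bad cell;
\item the irregular particles which are not good vertices.
\end{itemize}
We put $s:=1+\dist(\cdot,Z)$.

\begin{lem}[Exact matching]\label{lem:exact}
Let $p$ be a good vertex with $s(p)\ge C$. Then $w$ identifies the particles, bonds and triangles of $X$ near $p$ with those of $A$ near $\Psi(p)$, on discs of radius $c\,s(p)$. On these discs $w-\mathrm{id}$ has Lipschitz constant $O(\tau)$.
\end{lem}

\begin{proof}
A disc about $p$ of radius comparable to $s(p)$ meets no ray, edited edge or bad cell. In this disc the particles are the vertices of a triangulation of $\Omega'$ by aligned triangles, and the interpolant of $w$ has gradient $I+O(\tau)$. Since $\Gamma'$ is a polar graph, $w-\mathrm{id}$ is $O(\tau)$-Lipschitz on a smaller disc. Thus $w$ extends from there to an orientation preserving bi-Lipschitz map of the plane. It takes the arc of $\Gamma'$ through $p$ to an arc of $\partial\Omega_A$. The rest of the polar graph $\partial\Omega_A$ stays at distance $\gtrsim s(p)$ from $\Psi(p)$, and the claim follows.
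\end{proof}

Near the marks the matching is only approximate. Consider the patches $K$ of $A$ for which $1K$ meets $\Omega_A$. Let $a_K$ be the centre of $K$, let $p_K$ be a good vertex with $\Psi(p_K)$ nearest to $a_K$, and put $t_K:=p_K-\Psi(p_K)$. Since $\Psi$ is Lipschitz,
\begin{equation}\label{eq:feet}
\text{for any $x$ and $\rho$, only $O(1)$ patches of side $\rho$ have $|p_K-x|\lesssim\rho$.}
\end{equation}
Fix a large constant $\Lambda$. Define $\lambda_K$ by letting $\lambda_K\rho_K$ be the number of marks in $\BB(p_K,\Lambda\rho_K)$, plus the sum of the sides of the bad cells which meet this disc. By \eqref{eq:feet}, a bad cell of side $\rho'$ contributes $O(\sum_{\rho\gtrsim\rho'}\rho'/\rho)=O(1)$ to $\sum_K\lambda_K$, and so does a mark. Hence
\begin{equation}\label{eq:lambda}
\sum_K\lambda_K\lesssim\nu .
\end{equation}
We call $K$ \emph{tame} if $\lambda_K\le\lambda_0$, where $\lambda_0$ is a small constant.

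\begin{lem}[Approximate matching]\label{lem:charts}
Let $K$ be tame, and let $U_K:=\BB(a_K+t_K,100\rho_K)$. There is a primitive $w_K$ of $\beta$ which identifies the part of $X$ in $U_K$ with a part of $A$ containing $A\cap50K$. It satisfies $|w-w_K|\lesssim\lambda_K\rho_K$ and $|w_K(x)-x+t_K|\le\rho_K/10$. On $U_K$ we have $1+\dist(\cdot,\Gamma')\asymp\rho_K$.
\end{lem}

\begin{proof}
If $\lambda_K=0$, then $s(p_K)\ge\Lambda\rho_K$, and we take $w_K=w$ by Lemma~\ref{lem:exact}. Otherwise $\rho:=\rho_K\ge1/\lambda_0$ is large, and $K$ lies inside $\Omega_A$.

On the arc of $\Gamma'$ within $C\rho$ of $p_K$, the edited edges have total length $O(\lambda_0\rho)$ and the others are aligned. Hence $|\Psi(z)-z+t_K|\lesssim(\tau+\lambda_0)\rho$ there, with a constant independent of $\tau$ and $\lambda_0$. Both curves are polar graphs and $\Psi$ is monotone, so near $p_K$ the regions $\Omega'$ and $\Omega_A+t_K$ agree up to this error. It follows that the disc $\BB(a_K+t_K,200\rho)$ lies in $\Omega'$, at distance $\asymp\rho$ from $\Gamma'$. The cells which meet it have side $\asymp\rho$, so none of them is bad. Thus $U_K$ is covered by aligned triangles, and $\beta$ has a primitive $w_K$ there which agrees with $w$ at one particle.

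Every ray which meets $U_K$, or the radial segments from $U_K$ to $\Gamma'$, has its mark in $\BB(p_K,\Lambda\rho)$. This gives $|w-w_K|\lesssim\lambda_K\rho$. The bad cells and edited edges which meet these segments have total size $O(\lambda_0\rho)$, so one segment avoids them all. Integrating $\beta$ along this segment and through $U_K$, we obtain $|w(x)-x+t_K|\lesssim(\tau+\lambda_0)\rho$ on $U_K$. It remains to take $\tau$ and $\lambda_0$ small.
\end{proof}

We write $K'\sim K$ if $10K$ meets $10K'$, in which case their sides differ by a factor of at most $2$. We set $\bar\lambda_K:=\sum_{K'\sim K}\min\{1,\lambda_{K'}\}$, so that $\sum_K\bar\lambda_K\lesssim\nu$ by \eqref{eq:lambda}.

\begin{lem}[Gluing]\label{lem:glue}
Let $g_K$ be functions on the bonds of $A$, supported in $3K$, with $\nn{g_K}\le1$. Put $g:=\sum_Kg_K$, and define on the bonds of $X$
\[
\tilde g:=\sum_{K\text{ tame}}g_K\circ w_K ,
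\]
each term being zero outside $U_K$. Then $\nn{\tilde g}\lesssim1$ with respect to the cells of $\Gamma'$, and $\|\tilde g\circ w_K^{-1}-g\|_{5K}\lesssim\bar\lambda_K$ for tame $K$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:charts} and \eqref{eq:feet}, each cell $Q$ meets $O(1)$ of the discs $U_K$, all with $\rho_K\asymp\rho_Q$. This proves the first claim.

Since $w_K$ and $w_{K'}$ are both close to $w$, only patches $K'\sim K$ contribute to $\tilde g$ on $w_K^{-1}(5K)$. If such a $K'$ is tame, then $p_{K'}$ lies on the arc near $p_K$ on which $\Psi-\mathrm{id}$ is almost constant. Thus $|t_K-t_{K'}|\le\rho_K$, and $U_{K'}$ contains $w_K^{-1}(5K)$. On this set $w_{K'}-w_K$ is a constant $k\in\LL$ with $|k|\lesssim(\lambda_K+\lambda_{K'})\rho_K$. Indeed, either both maps equal $w$, or both are primitives of $\beta$ on a disc covered by triangles. Now $\|g_{K'}(\cdot+k)-g_{K'}\|\lesssim|k|/\rho_K$. A patch $K'\sim K$ which is not tame causes an error $O(1)\lesssim\min\{1,\lambda_{K'}\}$.
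\end{proof}

\section{Comparison of the energies}\label{sec:comparison}

\subsection{The lower bound}
We apply Lemma~\ref{lem:glue} to the families $(\chi_Ke^A)$ and $(S_K)$ from Proposition~\ref{prop:layer}. This gives a strain $\tilde e$ and a stress $\tilde S$ on $X$, with $\nn{\tilde e}\lesssim\delta/\kappa$. By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:excess}
\mathcal E:=\sum_b\phi(e_b,\tilde e_b)\gtrsim\|e-\tilde e\|^2/\alpha .
\end{equation}

\begin{prop}[Lower bound]\label{prop:lower}
We have
\[
E(X)\ge\mu N+P+D+3+J_A(e^A)+(1-o(1))\mathcal E-C\delta\nu .
\]
\end{prop}

\begin{proof}
\emph{Step 1: choice of pairs.} Let $c_1$ be small. For each particle $x$ we include in $\Pi$ the non-bonded pairs which start at $x$ and have $|\xi|\le c_1s(x)$. If $\BB(x,10c_1s(x))$ contains no irregular particle, we define $\xi$ by a bulk chart and use the canonical chain. Otherwise either there are no such pairs, or this disc contains a good vertex $p$ with $s(p)\asymp s(x)$. In the latter case we use Lemma~\ref{lem:exact} and copy the chain from $A$.

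Let $J_X$ be the resulting functional, and let $d_X:=1+\dist(\cdot,\Gamma')$. Lemma~\ref{lem:stress} applies with $r=\min\{d_X,s\}$; we write $\RR^X$ and $\RR^A$ for the remainders of $J_X$ and $J_A$. Since $\sum_xs(x)^{-10}\lesssim\nu$, \eqref{eq:split} gives
\begin{equation}\label{eq:EX}
E(X)=\mu N+P+D+3+J_X(e)+O(\delta\nu).
\end{equation}

\emph{Step 2: two regions.} Let $\NN:=\{s\ge\Lambda'd_X\}$, where the constant $\Lambda'$ is much larger than $\Lambda$. Around a particle $x\in\NN$, Lemma~\ref{lem:exact} identifies $X$ with $A$ on a disc of radius $\asymp s(x)$. By the monotonicity of $\Psi$, it also shows that $w$ is injective on $\NN$. On a smaller disc, still of radius $\asymp s(x)$, all patches involved have $\lambda_K=0$. There $\tilde g=g\circ w$ in Lemma~\ref{lem:glue}, and $J_X$ and $J_A$ contain the same pairs and chains, up to lengths $\asymp s(x)$. Consequently,
\begin{equation}\label{eq:near}
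\RR^X(t\tilde e)=\RR^A(te^A)\circ w+O(\delta s^{-10})\quad\text{on }\NN,\qquad0\le t\le1 .
\end{equation}
The contributions of $x$ to $J_X(0)$ and of $w(x)$ to $J_A(0)$ agree up to the same error.

A cell $Q\not\subset\NN$ is within $O(\rho_Q)$ of a mark, so the sum of $1/\rho_Q$ over these cells is $O(\nu)$. Likewise, let $\mathcal K$ be the set of patches with $s(p_K)<C\rho_K$, where $C$ is so large that all other patches have $\lambda_K=0$ and $U_K\subset\NN$. By \eqref{eq:feet}, $\sum_{\mathcal K}1/\rho_K\lesssim\nu$. On these cells and patches we need no cancellation, because \eqref{eq:residual} and \eqref{eq:lady} give
\begin{equation}\label{eq:far}
\|\RR^X(t\tilde e)\|_Q\lesssim\delta/\rho_Q+\delta\|s^{-10}\|_Q,\qquad\|\RR^A(te^A)\|_{5K}\lesssim\delta/\rho_K .
\end{equation}
In the same way, their total contributions to $J_X(0)$ and $J_A(0)$ are $O(\delta\nu)$.

\emph{Step 3: the energy of $\tilde e$.} For both functionals,
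\[
J(g)=J(0)+\tfrac12\kappa_*\|g\|^2+\int_0^1(\RR(tg),g)\,dt .
\]
By Step 2, the first and third terms for $J_X(\tilde e)$ and $J_A(e^A)$ differ by $O(\delta\nu)$. Only $O(\nu)$ patches are not tame, so Lemma~\ref{lem:glue} gives
\[
\|\tilde e\|^2=\sum_{K\text{ tame}}(\chi_Ke^A,\tilde e\circ w_K^{-1})=\|e^A\|^2+O(\delta^2\kappa^{-2}\nu).
\]
Hence
\begin{equation}\label{eq:i}
J_X(\tilde e)=J_A(e^A)+O(\delta\nu).
\end{equation}

\emph{Step 4: the stress of $\tilde e$.} Put $g_K:=\kappa_*\chi_Ke^A-S_K$. Then $\nn{g_K}\lesssim\delta$ and $\sum_Kg_K=-\RR^A(e^A)$, and
\[
\nabla J_X(\tilde e)-\tilde S=\RR^X(\tilde e)+\tilde g .
\]
On $\NN$ this is $O(\delta s^{-10})$ by \eqref{eq:near}. Outside $\NN$, the function $\tilde g$ is supported in the sets $w_K^{-1}(3K)$ with $K\in\mathcal K$ tame. By Lemma~\ref{lem:glue} and \eqref{eq:far}, its norm on each of them is $O(\delta(\bar\lambda_K+1/\rho_K))$. Using \eqref{eq:far} also for $\RR^X$, we conclude that
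\begin{equation}\label{eq:ii}
\|\nabla J_X(\tilde e)-\tilde S\|^2\lesssim\delta^2\nu .
\end{equation}

\emph{Step 5: the work of $\tilde S$.} For tame $K$, the strain $e\circ w_K^{-1}$ is flat at the interior vertices in $1K$, because it comes from a planar configuration. By Lemma~\ref{lem:glue}, $\|\tilde e\circ w_K^{-1}-e^A\|_{5K}\lesssim\delta\bar\lambda_K$. Hence \eqref{eq:atom} yields
\[
|(S_K,(e-\tilde e)\circ w_K^{-1})|\lesssim\delta\|e-\tilde e\|^2_{U_K}+\delta\bar\lambda_K .
\]
The discs $U_K$ have bounded overlap, so
\begin{equation}\label{eq:iii}
|(\tilde S,e-\tilde e)|\lesssim\delta\|e-\tilde e\|^2+\delta\nu .
\end{equation}

We now use \eqref{eq:convex} with $g=\tilde e$ and $g'=e$. By \eqref{eq:i}--\eqref{eq:iii},
\[
J_X(e)\ge J_A(e^A)+\mathcal E-C\delta\|e-\tilde e\|^2-C\delta\nu .
\]
The result follows from \eqref{eq:excess} and \eqref{eq:EX}.
\end{proof}

\subsection{Main result: finite crystallisation}\label{sec:main}

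\begin{thm}[Finite crystallisation]\label{thm:main}
There are absolute constants $\delta_0>0$ and $C$ with the following property. Let $V$ satisfy \textup{\textbf{(Sing)}}, \textup{\textbf{(Reg)}}, \textup{\textbf{(Well)}} and \textup{\textbf{(Dec)}} with $\delta\le\delta_0$, and let $X$ be a ground state with $N\ge3$ particles. Then, after a rigid motion, $X=y(A)$ for a perfect crystal $A$ of $N$ points and a map $y$ which satisfies \eqref{eq:main1} and \eqref{eq:main2}.
\end{thm}

\begin{proof}[Proof for large $N$]
We show that the conclusion eventually holds along the sequence fixed in \S\ref{sec:leading}. Since that sequence was arbitrary, this proves the theorem for $\delta\le\delta_0$ and $N\ge N_0$, with some absolute $N_0$.

\emph{Step 1: at most one imperfection.} The crystal of Proposition~\ref{prop:crystal} has $N$ points, so $E(X)$ is at most the right-hand side of \eqref{eq:upper}. By Proposition~\ref{prop:lower} and \eqref{eq:perimeter},
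\[
\tfrac23D+0.7B+(1-o(1))\mathcal E\le1+\big(\tfrac1{100}+o(1)\big)\nu .
\]
On a hot cell, $\|e\|_{20Q}\le2\|e-\tilde e\|_{20Q}$, because $\|\tilde e\|_{20Q}\lesssim\delta$. By \eqref{eq:excess}, the last term in the definition of $\nu$ is therefore $O(\sqrt\alpha\,\mathcal E)$. Hence
\begin{equation}\label{eq:final}
0.6\,(D+B)+0.9\,\mathcal E\le1.1 .
\end{equation}
In particular $D+B\le1$. Moreover there are no hot cells, since each would contribute more than $1$ to that term.

\emph{Step 2: $D=0$.} Suppose that $D=1$, so that $B=0$. By \eqref{eq:final}, $\mathcal E\le0.6$, and Lemma~\ref{lem:phi} shows that $|e_b|\le2\delta$ for every bond. In \eqref{eq:D} the term $k_\infty-P$ cannot equal $1$. Thus the bond graph fills $\Omega$, and its faces are triangles except for one quadrilateral $f$. The sides of $f$ are $1+O(\delta)$ and its diagonals exceed $1-2\delta$. So $f$ is within $O(\delta)$ of a rhombus with angles in $[\frac\pi3,\frac{2\pi}3]$.

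If a vertex of $f$ is not on $\Gamma$, all other angles at this vertex are $\frac\pi3+O(\delta)$. The angle of $f$ is then within $O(\delta)$ of $\frac\pi3$ or $\frac{2\pi}3$. One diagonal thus has length $1+O(\delta)<1+\alpha$ and is a bond, which is impossible.

Otherwise all four vertices lie on $\Gamma$, in their cyclic order. Since $B=0$, the argument increases by at least $1/(7R)$ along each edge of $\Gamma$. We may therefore label them $x_1,\dots,x_4$ so that their arguments increase, in steps between $1/(7R)$ and $C/R$. Then $x_2-x_1$ and $x_4-x_3$ both have a component at least $c$ in the direction $ix_1$. But they are opposite sides of $f$, so their sum is $O(\delta)$. This is again a contradiction.

\emph{Step 3: identification of $X$.} Now $X$ triangulates $\Omega$. Since $B\le1$, the cycle $\Gamma$ is chord-arc and has at most one gap, of at most $201$ edges. No cell is hot, so $m_Q\lesssim\alpha^{1/4}$ for every cell in \eqref{eq:poincare}. As in the proof of Lemma~\ref{lem:bad}, it follows that \emph{every} bond has direction $o(1)$ modulo $\frac\pi3$.

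Hence $\beta$ has a primitive $w:X\to\LL$ whose interpolant has gradient $I+o(1)$. As $\Gamma$ is chord-arc, $w-\mathrm{id}$ has Lipschitz constant $o(1)$ on $\Omega$, and we may take $w-\mathrm{id}=o(R)$. Thus $w$ is injective, and $A':=w(X)$ is an admissible perfect crystal with $P(A')=P$. We regard $e$ as a flat strain on $A'$. Then \eqref{eq:split} gives $E(X)=\mu N+P+3+J_{A'}(e)$. By \eqref{eq:convex}, Lemma~\ref{lem:phi} and \eqref{eq:atom},
\[
J_{A'}(e)\ge J_{A'}(e^{A'})+(c/\alpha-C\delta)\|e-e^{A'}\|^2 .
\]
Comparing with \eqref{eq:upper}, we find $e=e^{A'}$. The bond lengths determine $X$ up to a rigid motion, and Proposition~\ref{prop:layer}(i) gives \eqref{eq:main1} and \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof for $N<N_0$]
Fix $N$ and let $\delta\to0$; constants may now depend on $N_0$. Since $E(X)=-\#\{\text{bonds}\}+\sum_bW(e_b)+O(\delta)$, a ground state has at least $\lfloor3N-\sqrt{12N-3}\rfloor$ bonds. Along a subsequence the bond graph is fixed, and its components converge, after translations, to sets with distances at least $1$ in which all bonds have length $1$. By the theorem of Harborth, Heitmann and Radin, the graph is connected, and $X$ converges to a perfect crystal $A$ with the same bonds.

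Now $E(X)\le E(A)$ reads $J_A(e)\le J_A(0)$. By \eqref{eq:convex} and Lemma~\ref{lem:phi}, $\min\{\kappa\|e\|^2,\|e\|\}\lesssim\delta\|e\|$, and so $\|e\|\lesssim\delta/\kappa$. For bounded $N$ this implies \eqref{eq:main1} and \eqref{eq:main2}. We conclude by decreasing $\delta_0$ and undoing the normalisation $r_*=1$.
\end{proof}

\end{document}
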